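\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,bm,pifont}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand{\ag}{\mathrm{ag}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The Erd\H{o}s--Rothschild problem for large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A classical problem of Erd\H{o}s and Rothschild (1974) asks for the largest
number $F(n;s,K_{r+1})$ of $s$-edge-colorings without a monochromatic
$K_{r+1}$ that an $n$-vertex graph can have. Alon, Balogh, Keevash and
Sudakov (2004) solved it for $s\in\{2,3\}$ and large $n$. For $s\ge 4$, even
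the exponential growth rate was known, to our knowledge, for only five pairs
$(s,r)$. In this paper, we determine the growth rate for every $s$ and all but
finitely many $r$, including every prime power $r\ge s-1$. With four colors,
only $K_7$ remains open. Firstly, we use the supersaturation-stability method
to prove an explicit upper bound on the rate whenever $s\le 6$ or $r\ge 7$.
It is attained if and only if there is an $r$-ary MDS code of length $s$ and a
certain dimension $d=d(s)$. Secondly, when such a code exists, we give an
asymptotic formula for $F(n;s,K_{r+1})$ and show that every large extremal
graph is complete $r^d$-partite. It is the Tur\'an graph if $r^d$ divides $n$.
Thirdly, we show that our bound holds for every forbidden graph of chromatic
number $r+1$, and that its error is exponentially small in $s$ even when the
code does not exist.
\end{abstract}

\section{Introduction}

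Given a graph $H$, call a coloring of the edges of a graph $G$ with colors
$1,\ldots,s$ \emph{valid} if it has no monochromatic copy of $H$. Let
$F(n;s,H)$ be the maximum number of valid colorings of an $n$-vertex graph,
and call the graphs attaining this maximum \emph{extremal}. Every coloring of
the $r$-partite Tur\'an graph $T_{n,r}$ is valid for $K_{r+1}$, so
\begin{equation}\label{eq-trivial}
F(n;s,K_{r+1})\ge s^{e(T_{n,r})}.
\end{equation}
A denser graph has more colorings, but not all of them are valid. The
Erd\H{o}s--Rothschild problem \cite{Erd74,Erd92} asks for the best compromise.

\subsection{Extremal results for two and three colors}

Erd\H{o}s and Rothschild conjectured that \eqref{eq-trivial} is an equality
for triangles and two colors when $n$ is large. Yuster \cite{Yus96} proved
this, and Alon, Balogh, Keevash and Sudakov \cite{ABKS04} extended it to all
cliques and to three colors.

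\begin{theorem}[Alon--Balogh--Keevash--Sudakov, 2004]\label{thm-ABKS}
If $s\in\{2,3\}$, $r\ge 2$ and $n$ is sufficiently large, then
$F(n;s,K_{r+1})=s^{e(T_{n,r})}$, and $T_{n,r}$ is the only extremal graph.
\end{theorem}

H\`an and Jim\'enez \cite{HJ18} later lowered the required order $n$ by means
of hypergraph containers.

\subsection{Four or more colors}

For $s\ge 4$, the bound \eqref{eq-trivial} is exponentially far from the truth
\cite{ABKS04}. The first quantity to determine is then the \emph{growth rate}
\[ Q(s,r):=\lim_{n\to\infty}\frac{2}{n^2}\ln F(n;s,K_{r+1}). \]
It was shown in \cite{ABKS04} that this limit exists, and two of its values
were found.

\begin{theorem}[Alon--Balogh--Keevash--Sudakov, 2004]\label{thm-four}
We have $Q(4,2)=\frac14\ln 2+\frac12\ln 3$ and $Q(4,3)=\frac89\ln 3$.
\end{theorem}

Pikhurko and Yilma \cite{PY12} proved that the large extremal graphs in these
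two cases are $T_{n,4}$ and $T_{n,9}$. Botler, Corsten, Dankovics, Frankl,
H\`an, Jim\'enez and Skokan \cite{Bot19} treated triangles with five and six
colors. Pikhurko and Staden \cite{PS24} treated triangles with seven colors,
where the optimal colorings come from Hadamard matrices of order $8$.

There is also a general theory. Pikhurko, Staden and Yilma \cite{PSY17}
expressed $Q(s,r)$ as the optimum of a finite problem, and Pikhurko and Staden
\cite{PS23,PS24} showed how to pass from its solutions to the extremal graphs.
However, the size of this finite problem is bounded only in terms of a
multicolor Ramsey number. As far as we are aware, the five pairs above are the
only ones with $s\ge 4$ for which it has been solved. In particular, the
following problem has been open for every $r\ge 4$.

\begin{problem}[See \cite{ABKS04,PS24}]\label{prob-ER}
For $s\ge 4$, determine $Q(s,r)$ and the extremal graphs for
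$F(n;s,K_{r+1})$.
\end{problem}

We shall answer Problem \ref{prob-ER} for every number of colors and all
sufficiently large cliques. The growth rate is found exactly, and the large
extremal graphs are found up to an additive constant in their part sizes.

\section{Main results}

\subsection{The growth rate and MDS codes}

The answer involves a few constants that depend only on $s\ge 2$. For
$1\le t\le s-1$, put
\[ a_t:=\binom st\sum_{j=0}^t(-1)^{t-j}\binom tj\ln\frac{s}{s-j}. \]
For example, $a_1=s\ln\frac{s}{s-1}$ and
$a_2=\binom s2\ln\frac{(s-1)^2}{s(s-2)}$. These numbers are positive, and their
sum exceeds $\ln s$ (Lemma \ref{lem-coeff}). Let $d=d(s)$ be the least integer
with $a_1+\cdots+a_d\ge\ln s$. Define
\[ \beta_t:=a_t\quad(1\le t<d),\qquad
   \beta_d:=\ln s-(a_1+\cdots+a_{d-1}), \]
and
\[ Q^*(s,r):=\ln s-\sum_{t=1}^d\frac{\beta_t}{r^t}. \]
For $s=2,3,4,5,6,7$, we have $d=1,1,2,2,3,3$, respectively.

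An \emph{$(s,d,r)$-MDS code} is a set $C\subseteq[r]^s$ whose projection onto
any $d$ coordinates is a bijection from $C$ to $[r]^d$. Linearity is not
required. Such a code is also called an orthogonal array of strength $d$ and
index one.

\begin{theorem}\label{thm-rate}
Let $s,r\ge 2$ be integers with $s\le 6$ or $r\ge 7$, and let $d=d(s)$. Then
\[ Q(s,r)\le Q^*(s,r), \]
with equality if and only if an $(s,d,r)$-MDS code exists.
\end{theorem}

\noindent{\bf Remark.}
For $s\le 3$, the constant words form the required code, and we recover the
rate in Theorem \ref{thm-ABKS}. For $s\in\{4,5\}$, the code is equivalent to
$s-2$ mutually orthogonal Latin squares of order $r$, and
\[ Q^*(s,r)=\frac{r-1}{r^2}\bigl(s\ln(s-1)+(r+1-s)\ln s\bigr). \]
The pair $(4,3)$ gives the value $\frac89\ln 3$ of Theorem \ref{thm-four}.

\subsection{The extremal graphs}

When the code exists, we can describe the extremal graphs and count their
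valid colorings up to a factor $1+o(1)$.

\begin{theorem}\label{thm-exact}
Let $s,r,d$ be as in Theorem \ref{thm-rate}, put $m=r^d$, and suppose that an
$(s,d,r)$-MDS code exists. Then the following hold as $n\to\infty$.
\begin{itemize}
\item[\rm(a)] There are constants $C_0,\ldots,C_{m-1}>0$ such that, for
$n\equiv j\pmod m$,
\[ F(n;s,K_{r+1})=(C_j+o(1))\,e^{Q^*(s,r)n^2/2}. \]
\item[\rm(b)] For large $n$, every extremal graph is complete $m$-partite, and
each of its parts has size $n/m+O(1)$.
\item[\rm(c)] If $n$ is large and divisible by $m$, then $T_{n,m}$ is the only
extremal graph. Moreover, $C_0=m!\,A/(r!)^s$, where $A$ is the number of
$(s,d,r)$-MDS codes.
\end{itemize}
\end{theorem}

Known existence results for codes now give the following cases.

\begin{corollary}\label{cor-cases}
We have $Q(s,r)=Q^*(s,r)$, and the conclusions of Theorem \ref{thm-exact}
hold, in each of the following cases:
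\begin{itemize}
\item[\rm(a)] $s=4$ and $r\notin\{2,6\}$;
\item[\rm(b)] $s=5$ and $r\notin\{2,3,6,10\}$;
\item[\rm(c)] $s$ is arbitrary and $r\ge s-1$ is a prime power;
\item[\rm(d)] $s$ is arbitrary and $r$ is sufficiently large in terms of $s$.
\end{itemize}
\end{corollary}

\begin{proof}
In all four cases $s\le 6$ or $r\ge 7$, so we only need the code. Two
orthogonal Latin squares exist for the orders in (a) \cite{BSP60}, and three
mutually orthogonal ones exist for the orders in (b) \cite{CD07}. For a prime
power $r$, extended Reed--Solomon codes give $(s,d,r)$-MDS codes whenever
$d\le s\le r+1$ \cite[Chapter 11]{MS77}. Finally, an $(s,d,r)$-MDS code is a
decomposition of the complete $s$-partite $d$-uniform hypergraph with parts of
size $r$ into complete hypergraphs having one vertex in each part. For fixed
$s$ and $d$, such a decomposition exists for all large $r$ by the partite
decomposition theorem of Keevash \cite{Kee18}.
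\end{proof}

\subsection{An extension to general forbidden graphs}

Our third result shows that $Q^*(s,r)$ is very close to the truth even without
the code. It applies to any forbidden graph of chromatic number $r+1$.

\begin{theorem}\label{thm-general}
Let $s,r,d$ be as in Theorem \ref{thm-rate}, and let $H$ be a graph with
$\chi(H)=r+1$. Then
\[ Q^*(s,r)-2r^{-d}-o(1)\le\frac{2}{n^2}\ln F(n;s,H)\le Q^*(s,r)+o(1). \]
The term $2r^{-d}$ can be omitted if an $(s,d,r)$-MDS code exists.
\end{theorem}

\noindent{\bf Remark.}
Lemma \ref{lem-coeff} gives $d\ge s/4$. Thus for every $r\ge 7$ and every $s$,
the rate $Q(s,r)$ is determined to within $2r^{-s/4}$.

\subsection{Our approach and organization}

{\bf Our approach.}
We adapt the supersaturation-stability method that Li, Feng and Peng
\cite{LFP24} used for their spectral Lov\'asz--Simonovits theorem. The method
rests on an inequality of Balogh, Bushaw, Collares, Liu, Morris and
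Sharifzadeh \cite{BBCLMS17}, whose clique-free case is due to F\"uredi
\cite{Fur15}. By cutting a graph along vertex neighborhoods, one finds a
partition whose number of internal edges is bounded \emph{linearly}, with
explicit constants, by the edge deficiency and the number of cliques. In
\cite{LFP24}, this bound is fed back into the counting problem until the exact
structure is forced. We carry out this scheme for $s$ weighted graphs at once,
and we need only the clique-free case.

By \cite{PSY17}, we have to place $s$ graphs without $K_{r+1}$ on a common
vertex set so that they have few non-edges and these non-edges rarely overlap.
If the graphs are $r$-partite, this is a question about codes. We treat it by
a polynomial bound in the manner of Delsarte \cite{Del73}; the use of binomial
moments to show that MDS codes are optimal goes back to Ashikhmin and Barg
\cite{AB99}, and see also Cohn and Zhao \cite{CZ14}. The difficulty is that
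graphs of larger chromatic number can have smaller overlaps. Our main tool,
Theorem \ref{thm-overlap}, bounds this saving by a multiple of the edge
deficiency, and the multiple is small enough that the saving never covers the
loss. Qualitative stability would not suffice, because both quantities can be
of order $r^{-2}$.

\medskip
\noindent{\bf Organization.}
Section \ref{sec3} contains the reduction to a finite problem, the
construction from codes and the stability estimates. Theorems \ref{thm-rate},
\ref{thm-exact} and \ref{thm-general} are proved in Sections \ref{sec4},
\ref{sec5} and \ref{sec6}. Section \ref{sec7} discusses the cases that remain
open.

\medskip
\noindent{\bf Notation.}
We write $[k]=\{1,\ldots,k\}$ and $Q^*=Q^*(s,r)$. A \emph{weighted set}
$(V,\mu)$ is a finite set with a probability measure that is positive at every
point. Probabilities and expectations refer to two independent vertices $x,y$
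with law $\mu$. For a graph $G$ on $V$ and sets $S,T\subseteq V$, let
\[ e_\mu(S,T):=\Pr\bigl(x\in S,\ y\in T,\ xy\in E(G)\bigr),\qquad
   z(G):=\Pr\bigl(xy\notin E(G)\bigr). \]
A pair with $x=y$ always counts as a non-edge. The \emph{deficiency} of a
$K_{r+1}$-free graph $G$ is $\varepsilon(G):=z(G)-1/r$. The neighborhood of a
vertex $u$ is $N(u)$. For words $u,v\in[r]^s$, let $\ag(u,v)$ be the number of
coordinates in which they agree.

\section{Preliminaries}\label{sec3}

Fix $s,r\ge 2$. A \emph{pattern} $(V,\mu,\phi)$ is a weighted set together
with a list $\phi(xy)\subseteq[s]$ for each pair of distinct vertices, such
that every \emph{color graph} $G_c:=\{xy:c\in\phi(xy)\}$ is $K_{r+1}$-free. We
set $\phi(xx)=\varnothing$. The \emph{value} of the pattern is
\[ q:=\E\,\ln\max\{1,|\phi(xy)|\}. \]
A pattern is \emph{basic} if $|\phi(xy)|\ge 2$ whenever $x\ne y$.

\begin{theorem}[See \cite{PSY17}]\label{thm-PSY}
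The maximum value of a pattern is $Q(s,r)$, and it is attained by a basic
pattern.
\end{theorem}

Patterns of value $Q(s,r)$ are called \emph{optimal}. An \emph{extension} of a
pattern assigns lists $\phi(vx)\subseteq[s]$, $x\in V$, to a new vertex $v$ so
that all color graphs remain $K_{r+1}$-free. It is \emph{tight} if
\[ \sum_{x\in V}\mu(x)\ln\max\{1,|\phi(vx)|\}=Q(s,r). \]
The pair $(s,r)$ has the \emph{strong extension property} if, for every tight
extension of every basic optimal pattern, there is a vertex $u\in V$ with
$\phi(vx)=\phi(ux)$ for all $x\in V$. In particular, this requires
$\phi(vu)=\varnothing$.

A coloring of a complete multipartite graph with parts $(W_x)_{x\in V}$
\emph{follows} $\phi$ if every edge between $W_x$ and $W_y$ has its color in
$\phi(xy)$. Such a coloring has no monochromatic $K_{r+1}$. The next statement
is part of the exact theorem of Pikhurko and Staden. We use it only for
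Theorem \ref{thm-exact}.

\begin{theorem}[See \cite{PS24}]\label{thm-PS}
Suppose that $(s,r)$ has the strong extension property. Then for large $n$,
every extremal graph for $F(n;s,K_{r+1})$ is complete multipartite. If its
parts are $W_1,\ldots,W_k$, then all but an $o(1)$ proportion of its valid
colorings follow $\phi$ for some basic optimal pattern $([k],\mu,\phi)$, which
may depend on the coloring.
\end{theorem}

It is more convenient to count the colors that are missing from a list. Put
\[ g(j):=\ln\frac{s}{s-j}\quad(0\le j\le s-1),\qquad g(s):=\ln s. \]
Then the value of a pattern is
\begin{equation}\label{eq-value}
q=\ln s-\E\,g\bigl(s-|\phi(xy)|\bigr).
\end{equation}

\subsection{A polynomial lower bound for $g$}

Note that $a_t=\binom st\Delta^tg(0)$ for $1\le t\le s-1$, where $\Delta$ is
the forward difference operator.

\begin{lemma}\label{lem-coeff}
For $1\le t\le s-1$, we have
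\begin{equation}\label{eq-at}
\frac1t<a_t\le\frac1t+\frac{1}{2(s-t)}.
\end{equation}
Moreover, $d$ is well defined, $s/4\le d\le s-1$, and $0<\beta_d<a_d$.
\end{lemma}

\begin{proof}
For $0\le j\le s-2$, we have $\Delta g(j)=\int_0^1\frac{\mathrm du}{s-u-j}$. By
induction on $t$, the $(t-1)$-st difference of $j\mapsto 1/(b-j)$ at $0$ equals
$(t-1)!/\bigl(b(b-1)\cdots(b-t+1)\bigr)$. Hence
\[ a_t=\frac1t\int_0^1\prod_{i=0}^{t-1}\frac{s-i}{s-i-u}\,\mathrm du. \]
The integrand is increasing and convex in $u$. It equals $1$ at $u=0$ and
$s/(s-t)$ at $u=1$, which gives \eqref{eq-at}.

Since $\sum_{t=1}^{s-1}1/t>\ln s$, the integer $d$ exists and $d\le s-1$. If
$d<s/4$, then
\[ \sum_{t=1}^da_t\le 1+\ln d+\frac{d}{2(s-d)}<\ln s-\ln 4+\frac76<\ln s, \]
which is impossible. The definition of $d$ gives $0<\beta_d\le a_d$.

It remains to exclude $a_1+\cdots+a_d=\ln s$. The sum $a_1+\cdots+a_d$ is the
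value at $s$ of the polynomial of degree at most $d$ that interpolates $g$ at
$0,1,\ldots,d$. By Lagrange's formula, it equals $\sum_{j=0}^d\ell_jg(j)$,
where the numbers $\ell_j=\prod_{0\le i\le d,\,i\ne j}\frac{s-i}{j-i}$ are
nonzero rationals with sum $1$. So the equality would mean that
\begin{equation}\label{eq-logs}
\sum_{j=0}^d\ell_j\ln(s-j)=0.
\end{equation}
We claim that some prime divides exactly one of $s-d,\ldots,s$. The
Sylvester--Schur theorem \cite{Erd34} states that a product of $h$ consecutive
integers greater than $h$ has a prime factor greater than $h$. With $h=d+1$,
this proves the claim when $s-d>d+1$. Otherwise $s-d\le(s+1)/2$, and we may
take a prime in $(s/2,s]$ by Bertrand's postulate. The logarithms of the primes
are linearly independent over $\mathbb Q$, so the claim contradicts
\eqref{eq-logs}.
\end{proof}

Now define
\[ P(j):=\sum_{t=1}^d\beta_t\binom jt\Big/\binom st. \]

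\begin{lemma}\label{lem-poly}
The function $P$ is strictly increasing on $\{0,1,\ldots,s\}$. On this set we
have $P(j)\le g(j)$, with equality if and only if $j\le d-1$ or $j=s$.
\end{lemma}

\begin{proof}
Monotonicity holds because every $\beta_t$ is positive. Also
$P(s)=\sum_t\beta_t=\ln s=g(s)$. For $0\le j\le s-1$, Newton's formula gives
\begin{equation}\label{eq-newton}
g(j)=\sum_{t=1}^{s-1}a_t\binom jt\Big/\binom st.
\end{equation}
By Lemma \ref{lem-coeff}, the difference $g(j)-P(j)$ is therefore a combination
of $\binom jd,\ldots,\binom j{s-1}$ with positive coefficients. It is zero for
$j\le d-1$ and positive for $d\le j\le s-1$.
\end{proof}

\subsection{The tightness of the bound in Theorem \ref{thm-rate}}

Every nonempty set $C\subseteq[r]^s$ defines a pattern, with the uniform
measure on $C$ and the lists $\phi(xy)=\{c:x_c\ne y_c\}$. Its color graphs are
$r$-partite, and $s-|\phi(xy)|=\ag(x,y)$. We call it the \emph{pattern of $C$}.

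\begin{example}\label{exam}
Let $C$ be an $(s,d,r)$-MDS code. Then for every word $w\in[r]^s$,
\begin{equation}\label{eq-row}
\frac{1}{|C|}\sum_{x\in C}P(\ag(w,x))=\ln s-Q^*.
\end{equation}
Moreover, the pattern of $C$ is basic and has value $Q^*$.
\end{example}

\begin{proof}
For $t\le d$, exactly an $r^{-t}$ proportion of the codewords agree with $w$ on
any given $t$ coordinates. Thus the average of $\binom{\ag(w,x)}{t}$ over
$x\in C$ is $\binom str^{-t}$, and \eqref{eq-row} follows. Distinct codewords
agree in at most $d-1\le s-2$ coordinates. Hence the pattern is basic, and
Lemma \ref{lem-poly} gives $g(\ag(x,y))=P(\ag(x,y))$ for all $x,y\in C$. By
\eqref{eq-value} and \eqref{eq-row}, the value is $Q^*$.
\end{proof}

\subsection{Stability for weighted graphs}

We start with the clique-free case of the supersaturation-stability
inequality. We include its short proof, since we need it with vertex weights.

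\begin{theorem}[See \cite{Fur15,BBCLMS17}]\label{thm-stab}
Let $G$ be a $K_{r+1}$-free graph on a weighted set $(V,\mu)$. There is a
partition $V=S_1\cup\cdots\cup S_r$, possibly with empty parts, such that
\[ \sum_{i=1}^re_\mu(S_i,S_i)\le z(G)-\sum_{i=1}^r\mu(S_i)^2\le\varepsilon(G). \]
In particular, $\varepsilon(G)\ge 0$. If $\varepsilon(G)=0$, then $G$ is
complete $r$-partite.
\end{theorem}

\begin{proof}
Let $U_1=V$. As long as $U_i\ne\varnothing$, choose $u_i\in U_i$ to maximize
$\mu(N(u_i)\cap U_i)$, and put $U_{i+1}=U_i\cap N(u_i)$ and
$S_i=U_i\setminus U_{i+1}$. The chosen vertices form a clique, so the process
stops after at most $r$ steps. Let all later sets be empty. The choice of $u_i$
gives
\[ e_\mu(S_i,S_i)+e_\mu(S_i,U_{i+1})=e_\mu(S_i,U_i)\le\mu(S_i)\mu(U_{i+1}). \]
Since $1-z(G)=\sum_i\bigl(e_\mu(S_i,S_i)+2e_\mu(S_i,U_{i+1})\bigr)$, we obtain
\[ 1-z(G)+\sum_ie_\mu(S_i,S_i)\le 2\sum_i\mu(S_i)\mu(U_{i+1})
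   =1-\sum_i\mu(S_i)^2. \]
This is the first inequality, and the second follows from
$\sum_i\mu(S_i)^2\ge 1/r$. If $\varepsilon(G)=0$, then each $S_i$ is
independent and $z(G)=\sum_i\mu(S_i)^2$. So all pairs between different parts
are edges.
\end{proof}

Let $\nu$ be any nonnegative function on $V$. Applying $\varepsilon\ge 0$ on
the support of $\nu$, we get the weighted Tur\'an inequality
\begin{equation}\label{eq-turan}
\sum_{(x,y)\in V^2:\ xy\notin E(G)}\nu(x)\nu(y)\ge\frac{\nu(V)^2}{r}.
\end{equation}

We also need a version in which vertices are deleted instead of edges. It uses
the theorem of Andr\'asfai, Erd\H{o}s and S\'os \cite{AES74}: a $K_{r+1}$-free
graph of order $n$ with minimum degree greater than $\frac{3r-4}{3r-1}n$ is
$r$-partite.

\begin{lemma}\label{lem-vertex}
Let $G$ be a $K_{r+1}$-free graph on a weighted set $(V,\mu)$. There is a set
$U\subseteq V$ such that $G[U]$ is $r$-partite and
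\[ \mu(U)^2\ge 1-r(3r-1)\,\varepsilon(G). \]
\end{lemma}

\begin{proof}
Fix $\theta$ with $\frac1r<\theta<\frac{3}{3r-1}$. Among all functions $\nu$ on
$V$ with $0\le\nu\le\mu$, choose one that maximizes
\[ \Phi(\nu):=\theta\,\nu(V)^2-\sum_{(x,y)\in V^2:\ xy\notin E(G)}\nu(x)\nu(y), \]
and let $U$ be its support. For $x\in U$, decreasing $\nu(x)$ cannot increase
$\Phi$, so the partial derivative of $\Phi$ with respect to $\nu(x)$ is
nonnegative. This means that
\[ \nu(N(x))\ge(1-\theta)\nu(V)>\frac{3r-4}{3r-1}\,\nu(V). \]
The resulting strict inequalities persist when $\nu$ is replaced by nearby
positive rational weights on $U$. If $U\ne\varnothing$, then some blow-up of
$G[U]$ satisfies the Andr\'asfai--Erd\H{o}s--S\'os condition. Hence $G[U]$ is
$r$-partite. By \eqref{eq-turan} and the choice of $\nu$,
\[ \Bigl(\theta-\frac1r\Bigr)\mu(U)^2\ge\Bigl(\theta-\frac1r\Bigr)\nu(V)^2
   \ge\Phi(\nu)\ge\Phi(\mu)=\theta-\frac1r-\varepsilon(G). \]
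Now let $\theta\to\frac{3}{3r-1}$, so that
$\theta-\frac1r\to\frac{1}{r(3r-1)}$. As there are only finitely many sets $U$,
the lemma follows.
\end{proof}

\subsection{Common non-edges of clique-free graphs}

The union of $t$ graphs that are $r$-partite is $r^t$-partite, so its non-edges
have measure at least $r^{-t}$. This fails for $K_{r+1}$-free graphs. For
instance, $K_5$ is the union of two pentagons, and $z(K_5)=1/5<1/4$ for the
uniform measure. The next theorem controls the failure by the deficiencies. Put
\[ \kappa_t:=\min\Bigl\{1,\ \frac{3r-1}{r^{t-1}}\Bigr\}. \]

\begin{theorem}\label{thm-overlap}
Let $t\ge 2$, and let $G_1,\ldots,G_t$ be $K_{r+1}$-free graphs on a weighted
set $(V,\mu)$. Then
\[ z(G_1\cup\cdots\cup G_t)\ge\frac{1}{r^t}
   -\kappa_t\,\frac{t-1}{t}\sum_{i=1}^t\varepsilon(G_i). \]
\end{theorem}

\begin{proof}
Write $z=z(G_1\cup\cdots\cup G_t)$. We may assume that $G_t$ has the largest
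deficiency, so that
\[ \sigma:=\sum_{i=1}^{t-1}\varepsilon(G_i)
   \le\frac{t-1}{t}\sum_{i=1}^t\varepsilon(G_i). \]
It suffices to prove that $z\ge r^{-t}-\kappa_t\sigma$. Suppose that a set
$U\subseteq V$ is split into at most $r^{t-1}$ cells. Applying
\eqref{eq-turan} to $G_t$ in each cell, and then the Cauchy--Schwarz
inequality, we get
\begin{equation}\label{eq-cells}
\Pr\bigl(x,y\text{ lie in a common cell and }xy\notin E(G_t)\bigr)
\ge\frac{\mu(U)^2}{r^t}.
\end{equation}
We use \eqref{eq-cells} in two ways.

First, let $U=V$, and take the common refinement of the partitions that Theorem
\ref{thm-stab} gives for $G_1,\ldots,G_{t-1}$. For each $i<t$, the probability
that $x,y$ lie in a common cell and $xy\in E(G_i)$ is at most
$\varepsilon(G_i)$. Hence $z\ge r^{-t}-\sigma$.

Second, let $U_i$ be the set that Lemma \ref{lem-vertex} gives for $G_i$, and
let $U=U_1\cap\cdots\cap U_{t-1}$. The union bound for the random pair $(x,y)$
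yields
\[ \mu(U)^2\ge 1-\sum_{i=1}^{t-1}\bigl(1-\mu(U_i)^2\bigr)\ge 1-r(3r-1)\sigma. \]
The $r$-partitions of the graphs $G_i[U_i]$ split $U$ into at most $r^{t-1}$
cells, and each cell is independent in all of $G_1,\ldots,G_{t-1}$. So
\eqref{eq-cells} gives $z\ge r^{-t}-(3r-1)r^{1-t}\sigma$. The two bounds
together prove the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm-rate}}\label{sec4}

In this section we assume that $s\le 6$ or $r\ge 7$. Let $(V,\mu,\phi)$ be a
pattern with value $q$ and color graphs $G_1,\ldots,G_s$. Let
$\bar\varepsilon$ be the average of their deficiencies. The proof has three
steps.

\begin{itemize}
\item[\ding{73}] We check that the linear coefficient $\beta_1$ is larger than
the total saving that Theorem \ref{thm-overlap} allows in the higher terms; see
Lemma \ref{lem-slack}.
\item[\ding{73}] We deduce that $q\le Q^*-\eta\bar\varepsilon$ for some
$\eta>0$; see Lemma \ref{lem-main}.
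\item[\ding{73}] If $q=Q^*$, then every color graph is complete $r$-partite,
and the $s$ partitions form a code; see Lemma \ref{lem-equality}.
\end{itemize}

\begin{lemma}\label{lem-slack}
We have $\eta:=\beta_1-\sum_{t=2}^d(t-1)\kappa_t\beta_t>0$.
\end{lemma}

\begin{proof}
For $s\le 3$, we have $d=1$ and $\eta=\beta_1>0$. For $4\le s\le 7$, the
coefficients are as follows, rounded to three decimals. In each row the last
coefficient is positive and less than $1/d$, which confirms the value of $d$ by
\eqref{eq-at}.
\[
\begin{array}{c|c|ccc}
s&d&\beta_1&\beta_2&\beta_3\\ \hline
4&2&1.151&0.236&\\
5&2&1.116&0.494&\\
6&3&1.094&0.612&0.086\\
7&3&1.079&0.592&0.275
\end{array}
\]
For $4\le s\le 6$, the bound $\kappa_t\le 1$ gives $\eta>0.3$. For $s\ge 7$, we
have $r\ge 7$, and so $\kappa_t\le 20\cdot 7^{1-t}$ for all $t\ge 3$. When
$s=7$, the table then gives $\eta>0.2$.

Let $s\ge 8$. By \eqref{eq-at}, we have $a_1<\ln s$, so
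$\beta_1=a_1=-s\ln(1-\frac1s)\ge 1+\frac{1}{2s}$. Using $\beta_t\le a_t$ and
\eqref{eq-at}, we find
\[ \beta_1-\beta_2\ge\frac12+\frac{1}{2s}-\frac{1}{2(s-2)}
   \ge\frac12-\frac1{48}>0.47. \]
Similarly, $2\beta_3\le\frac{13}{15}$, $3\beta_4\le\frac98$, and
$(t-1)\beta_t\le\frac{t+1}{2}$ for $t\ge 5$, whenever these coefficients are
defined. Therefore
\begin{align*}
\sum_{t=3}^d(t-1)\kappa_t\beta_t
&\le\frac{13}{15}\cdot\frac{20}{49}+\frac98\cdot\frac{20}{343}
   +\sum_{t\ge 5}\frac{10(t+1)}{7^{t-1}}\\
&<0.354+0.066+0.030=0.45.
\end{align*}
Here the series has first term $60/2401$, and the ratio of consecutive terms is
at most $1/6$. Hence $\eta>0.02$.
\end{proof}

For $I\subseteq[s]$, let
\[ z_I:=z\Bigl(\bigcup_{c\in I}G_c\Bigr)
   =\Pr\bigl(\phi(xy)\cap I=\varnothing\bigr), \]
and let $\bar z_t$ be the average of $z_I$ over all sets $I$ of size $t$.
Counting the $t$-sets of missing colors gives
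$\E\binom{s-|\phi(xy)|}{t}=\binom st\bar z_t$. By \eqref{eq-value} and Lemma
\ref{lem-poly},
\begin{equation}\label{eq-moments}
\ln s-q=\E\,g\bigl(s-|\phi(xy)|\bigr)\ge\E\,P\bigl(s-|\phi(xy)|\bigr)
=\sum_{t=1}^d\beta_t\bar z_t.
\end{equation}

\begin{lemma}\label{lem-main}
We have $q\le Q^*-\eta\bar\varepsilon$.
\end{lemma}

\begin{proof}
By definition, $\bar z_1=1/r+\bar\varepsilon$. For $t\ge 2$, averaging Theorem
\ref{thm-overlap} over all $t$-sets of colors gives
$\bar z_t\ge r^{-t}-(t-1)\kappa_t\bar\varepsilon$. Substituting into
\eqref{eq-moments}, we obtain
\[ \ln s-q\ge\sum_{t=1}^d\frac{\beta_t}{r^t}+\eta\bar\varepsilon
   =\ln s-Q^*+\eta\bar\varepsilon.\qedhere \]
\end{proof}

\begin{lemma}\label{lem-equality}
If the pattern is basic and $q=Q^*$, then it is isomorphic to the pattern of an
$(s,d,r)$-MDS code.
\end{lemma}

\begin{proof}
Lemmas \ref{lem-slack} and \ref{lem-main} force $\varepsilon(G_c)=0$ for every
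$c$. By Theorem \ref{thm-stab}, each $G_c$ is complete $r$-partite. Label its
parts by $[r]$, and let $x_c$ be the label of the part containing $x$. Then
$\phi(xy)=\{c:x_c\ne y_c\}$. Since the pattern is basic, distinct vertices
receive distinct words $(x_1,\ldots,x_s)$. So we may regard $V$ as a subset of
$[r]^s$.

Now $z_I$ is the probability that $x$ and $y$ agree on $I$. By the
Cauchy--Schwarz inequality, $z_I\ge r^{-|I|}$, with equality if and only if the
projection of $\mu$ onto $[r]^I$ is uniform. Thus \eqref{eq-moments} gives
\[ \ln s-Q^*=\E\,g(\ag(x,y))\ge\E\,P(\ag(x,y))
   \ge\sum_{t=1}^d\frac{\beta_t}{r^t}=\ln s-Q^*. \]
Both inequalities must be equalities. By Lemma \ref{lem-poly}, the first one
shows that distinct words of $V$ agree in at most $d-1$ coordinates. So the
projection of $V$ onto any $d$ coordinates is injective. Since $\beta_d>0$, the
second one shows that this projection carries $\mu$ to the uniform measure on
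$[r]^d$. Hence $V$ is an $(s,d,r)$-MDS code and $\mu$ is uniform.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm-rate}}]
Since $\eta>0$ and $\bar\varepsilon\ge 0$, Lemma \ref{lem-main} and Theorem
\ref{thm-PSY} give $Q(s,r)\le Q^*$. If an $(s,d,r)$-MDS code exists, then
equality holds by Example \ref{exam}. Conversely, if $Q(s,r)=Q^*$, then Theorem
\ref{thm-PSY} provides a basic pattern of value $Q^*$, and Lemma
\ref{lem-equality} provides the code.
\end{proof}

\section{Proof of Theorem \ref{thm-exact}}\label{sec5}

Assume the hypotheses of Theorem \ref{thm-exact}. Then $Q(s,r)=Q^*$. By Example
\ref{exam} and Lemma \ref{lem-equality}, the basic optimal patterns are exactly
the patterns of $(s,d,r)$-MDS codes, up to isomorphism. Each of them has
$m=r^d$ vertices.

\begin{lemma}\label{lem-extension}
The pair $(s,r)$ has the strong extension property.
\end{lemma}

\begin{proof}
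Consider a tight extension of the pattern of a code $C$ by a vertex $v$. Each
color graph on $C$ is complete $r$-partite with $r$ nonempty parts. Since $v$
creates no $K_{r+1}$ in color $c$, there is a symbol $w_c\in[r]$ such that
$c\notin\phi(vx)$ whenever $x_c=w_c$. Put $w=(w_1,\ldots,w_s)$. For every
$x\in C$, we have
\begin{equation}\label{eq-inclusion}
\phi(vx)\subseteq\{c:w_c\ne x_c\},
\end{equation}
and so Lemma \ref{lem-poly} gives
\[ g\bigl(s-|\phi(vx)|\bigr)\ge P\bigl(s-|\phi(vx)|\bigr)\ge P(\ag(w,x)). \]
The average of the left side over $x\in C$ is $\ln s-Q^*$, because the
extension is tight. The right side has the same average by \eqref{eq-row}.
Hence both inequalities are equalities for every $x\in C$. By Lemma
\ref{lem-poly}, equality holds in \eqref{eq-inclusion}, and $\ag(w,x)$ is
either at most $d-1$ or equal to $s$.

Some codeword $u$ agrees with $w$ in the first $d$ coordinates. It follows that
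$u=w$, and so $\phi(vx)=\phi(ux)$ for all $x\in C$.
\end{proof}

Let $\mathcal P$ be the set of list assignments $\phi$ of the basic optimal
patterns on the vertex set $[m]$. Each of them arises from a bijection between
$[m]$ and an $(s,d,r)$-MDS code. Two such bijections give the same $\phi$ if
and only if they differ by a permutation of the symbols in each coordinate.
Every symbol occurs in every coordinate, so
\[ |\mathcal P|=\frac{m!\,A}{(r!)^s}. \]
For $\phi\in\mathcal P$, let $M_\phi$ be the $m\times m$ matrix whose $(i,k)$
entry is $g(s-|\phi(ik)|)$. Its diagonal entries are $\ln s$.

\begin{lemma}\label{lem-count}
Let $\phi\in\mathcal P$. Then
$\bm y^{\mathrm T}M_\phi\bm y\ge\beta_d\|\bm y\|^2$ for all
$\bm y\in\mathbb R^m$. If $G$ is a complete $m$-partite graph of order $n$ with
part sizes $n_i=n/m+y_i$, then the number of colorings of $G$ that follow
$\phi$ is
\[ \exp\Bigl(\frac12Q^*n^2-\frac12\bm y^{\mathrm T}M_\phi\bm y\Bigr). \]
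\end{lemma}

\begin{proof}
Identify $[m]$ with a code that defines $\phi$. For $I\subseteq[s]$, let $J_I$
be the $0$--$1$ matrix recording which pairs of codewords agree on $I$. Since
$g$ and $P$ coincide at all agreement numbers of the code,
\[ M_\phi=\sum_{t=1}^d\beta_t\binom st^{-1}\sum_{|I|=t}J_I. \]
Each $J_I$ is a direct sum of all-ones blocks, so it is positive semidefinite.
For $|I|=d$, it is the identity matrix. This proves the first assertion.

The logarithm of the number of colorings following $\phi$ is
\[ \sum_{i<k}n_in_k\ln|\phi(ik)|
   =\frac12n^2\ln s-\frac12\sum_{i,k}(M_\phi)_{ik}\,n_in_k. \]
By \eqref{eq-row}, every row of $M_\phi$ has sum $m(\ln s-Q^*)$. Since
$\sum_iy_i=0$, the last sum equals
$n^2(\ln s-Q^*)+\bm y^{\mathrm T}M_\phi\bm y$, as required.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm-exact}}]
Let $n\equiv j\pmod m$. The vector $\bm y$ of any complete $m$-partite graph of
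order $n$ lies in the set
\[ Y_j:=\Bigl\{\bm y\in(\mathbb Z-j/m)^m:\ \sum_iy_i=0\Bigr\}. \]
By Lemma \ref{lem-count},
\begin{equation}\label{eq-psi}
\Psi(\bm y):=\sum_{\phi\in\mathcal P}e^{-\bm y^{\mathrm T}M_\phi\bm y/2}
\le|\mathcal P|\,e^{-\beta_d\|\bm y\|^2/2}.
\end{equation}
Hence $\Psi$ attains a positive maximum on $Y_j$. Call this maximum $C_j$, and
fix a vector $\bm y^*\in Y_j$ attaining it.

For the lower bound, take the complete $m$-partite graph with part sizes
$n/m+y_i^*$. If $\phi,\phi'\in\mathcal P$ are distinct, then for some pair $ik$
the set $\phi(ik)\cap\phi'(ik)$ is a proper subset of one of the two lists. So
at most $e^{Q^*n^2/2-\Omega(n^2)}$ colorings follow both $\phi$ and $\phi'$.
Lemma \ref{lem-count} now yields
\begin{equation}\label{eq-lower}
F(n;s,K_{r+1})\ge(C_j-o(1))\,e^{Q^*n^2/2}.
\end{equation}

For the upper bound, let $G$ be an extremal graph of large order $n$. By Lemma
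\ref{lem-extension} and Theorem \ref{thm-PS}, the graph $G$ is complete
$m$-partite, and almost all of its valid colorings follow a member of
$\mathcal P$. If its part sizes are $n/m+y_i$, then
\begin{equation}\label{eq-upper}
F(n;s,K_{r+1})\le(1+o(1))\,\Psi(\bm y)\,e^{Q^*n^2/2}.
\end{equation}
Since $\Psi(\bm y)\le C_j$, this proves (a). Comparing \eqref{eq-lower} with
\eqref{eq-upper}, we also get $\Psi(\bm y)\ge C_j-o(1)$. By \eqref{eq-psi}, the
vector $\bm y$ is bounded, which proves (b).

Finally, let $j=0$. Then $\Psi(\bm 0)=|\mathcal P|$. Every other vector in
$Y_0$ has $\|\bm y\|^2\ge 2$, and hence
$\Psi(\bm y)\le|\mathcal P|e^{-\beta_d}$. Thus $C_0=|\mathcal P|$, and for
large $n$ an extremal graph must have $\bm y=\bm 0$. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm-general}}\label{sec6}

We use a theorem of Erd\H{o}s, Frankl and R\"odl \cite{EFR86}: if
$\chi(H)=r+1$, $\delta>0$ and $n$ is sufficiently large, then every $H$-free
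graph of order $n$ can be made $K_{r+1}$-free by deleting at most $\delta n^2$
edges.

\begin{proof}[{\bf Proof of Theorem \ref{thm-general}}]
Fix a small $\delta>0$. Consider an $n$-vertex graph $G$ and an $s$-coloring of
it with no monochromatic $H$. Applying the above theorem to each color, we find
a set $D$ of at most $s\delta n^2$ edges such that $G-D$ has no monochromatic
$K_{r+1}$. There are at most $(e/\delta)^{s\delta n^2}$ choices for $D$ and the
colors on it. Hence
\[ F(n;s,H)\le(e/\delta)^{s\delta n^2}F(n;s,K_{r+1}). \]
Since $\delta$ is arbitrary, the upper bound follows from Theorem
\ref{thm-rate}.

For the lower bound, let $C\subseteq[r]^s$, and let $q$ be the value of its
pattern. The graph $T_{n,|C|}$ has $e^{(q+o(1))n^2/2}$ colorings that follow
this pattern. All their color classes are $r$-partite, and so they are
$H$-free. If $C$ is an $(s,d,r)$-MDS code, then $q=Q^*$ by Example \ref{exam}.
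This covers the case $d=1$, where the constant words form such a code.

For $d\ge 2$, take $C=[r]^s$. Then $\E\binom{\ag(x,y)}{t}=\binom str^{-t}$ for
every $t$. The right side of \eqref{eq-newton} equals $g(j)$ for $j<s$, and it
is at least $g(s)=\ln s$ for $j=s$. Also, \eqref{eq-at} gives $a_t\le 1$ for
$2\le t\le s-1$. By \eqref{eq-value},
\[ q\ge\ln s-\sum_{t=1}^{s-1}\frac{a_t}{r^t}
   \ge Q^*-\sum_{t=d}^{s-1}\frac{a_t}{r^t}\ge Q^*-2r^{-d}.\qedhere \]
\end{proof}

\section{Concluding remarks}\label{sec7}

For each $s$, Corollary \ref{cor-cases} leaves finitely many cliques. With four
colors, Theorem \ref{thm-four} covers the triangle, so only $K_7$ is left.
There are no two orthogonal Latin squares of order $6$ (see \cite{CD07}), and
hence Theorem \ref{thm-rate} gives $Q(4,6)<Q^*(4,6)$.

\begin{problem}
Determine $Q(4,6)$.
\end{problem}

\noindent{\bf Remark.}
Design theory cannot be avoided in the remaining cases. By Theorem
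\ref{thm-rate}, the equality $Q(5,10)=Q^*(5,10)$ holds if and only if there are
three mutually orthogonal Latin squares of order $10$. Sporadic codes also
settle further cases. For example, the hexacode is a $(6,3,4)$-MDS code, so the
large extremal graphs for $K_5$ and six colors are complete $64$-partite.

\medskip
The assumption that $s\le 6$ or $r\ge 7$ enters only through Lemma
\ref{lem-slack}. In particular, our results do not cover triangles with eight
or more colors. We expect the upper bound to hold without this assumption.

\begin{conjecture}
For all $s,r\ge 2$, we have $Q(s,r)\le Q^*(s,r)$.
\end{conjecture}

When $r^d$ does not divide $n$, the proof of Theorem \ref{thm-exact} shows that
the part sizes of a large extremal graph maximize the function $\Psi$ in
\eqref{eq-psi}. We have not shown that these sizes differ by at most one.

\begin{problem}
Under the hypotheses of Theorem \ref{thm-exact}, is $T_{n,r^d}$ the only
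extremal graph for every sufficiently large $n$?
\end{problem}

\end{document}
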